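\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{theorem}

\title{Grey relations and isomorphism of countable models of first-order theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definicja}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\lev}{\mathrm{lev}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract.}
We construct complete first-order theories whose isomorphism relations are Borel bireducible with $E_0$, with $E_{\infty}$ and with $E_0^{\omega}$.
This answers a question of G.~Hjorth and A.~Kechris.
More generally, we realise in this way the universal orbit equivalence relation of every Polish group which has a basis of open normal subgroups.
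\end{quote}

\section{Introduction}

Let $T$ be a complete first-order theory in a countable language.
Its countable models form an invariant Borel subset of a logic $S_{\infty}$-space, and isomorphism on this set is an orbit equivalence relation $\cong_T$.
We study the place of such relations in the order of Borel reducibility.

For sentences of $L_{\omega_1\omega}$ the picture is very rich, since every orbit equivalence relation of a closed subgroup of $S_{\infty}$ occurs up to bireducibility \cite{bk}.
First-order theories are constrained by compactness.
Equality of reals and equality of countable sets of reals, $=^+$, are realised by such theories, but no example between them has been known.
G.~Hjorth and A.~Kechris asked whether $\cong_T$ can be essentially countable without being smooth.
D.~Marker \cite{marker} recorded this question and proved that the answer is negative when $T$ has uncountably many types.
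R.~Rast and D.~Sahota \cite{rs} showed that for o-minimal $T$ the relation $\cong_T$ is smooth, bireducible with $=^+$, or Borel complete.
The question appears in the following form as Problem 11.1 of the recent collection \cite{problems}.
\begin{quote}
Is there a complete first-order theory $T$ such that $\cong_T$ lies strictly between equality and $=^+$?
Can it be, for example, $E_0$, $E_{\infty}$ or $E_0^{\omega}$?
\end{quote}
We prove that all three relations occur (Corollary \ref{answer}).
The closest earlier result of this kind that we know is due to M.~Harrison-Trainor \cite{ht}, who found a first-order theory Borel equivalent to the non-elementary class of abelian $p$-groups.
Isomorphism in that class is not Borel, and the construction is specific to groups.

There are two obstacles.
The relation $E_{\infty}$ is the translation relation on subsets of the free group $F_2$.
To describe such a subset one says that any two points differ by some element of $F_2$.
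This is an infinite disjunction, so compactness produces models with many independent copies of the group.
Moreover, in the obvious language the type of a point determines the whole subset, and then Marker's theorem applies.

We overcome both obstacles with order-valued relations, which resemble the tools that A.~Ivanov and B.~Majcher-Iwanow \cite{imi} used to free the generalised model theory of H.~Becker from the assumption $G\le S_{\infty}$.
They replace subsets and open subgroups by the {\em grey} subsets and subgroups of I.~Ben Yaacov and J.~Melleray \cite{bym}.
These are functions whose cones play the role of the missing sets, and invariance becomes an inequality.
Our relations, which we also call grey, take their values in an ordered sort $Q$ of the theory itself, so that the theory remains classical.

The infinite disjunction is replaced by a grey relation $\tau$, a deadline by which a pair must receive its label.
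The labels are revealed by a sequence of maps.
The names of these maps are invariant under a grey equivalence relation $v$.
If $Q$ has a least nonstandard element, then at this element all deadlines are standard and the cones of $v$ can single out one sequence of maps.
Its direct limit is the object we wish to code.
Everywhere else no infinite sequence of maps is singled out, and the structure turns out to be unique.

Several ingredients are classical.
The sort $Q$ is Ehrenfeucht's dense order with an increasing sequence of constants \cite{vaught}.
The sorts of names are variants of the dense trees with a named branch of M.~Peretyat'kin \cite{per}.
Sorts which parametrise generic structures are also a familiar device, see for example \cite{cr}.

In Section 2 we attach a complete theory to each hereditary class of finite labelled sets.
In Section 3 we classify its countable models.
Section 4 applies this to Polish group actions.
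First we fix our conventions.

\paragraph{Borel reducibility.}
We write $E\le_B F$ for Borel reducibility and $E\sim_B F$ for bireducibility.
By $\id$ we denote equality on $2^{\omega}$, by $E_0$ eventual equality on $2^{\omega}$, and by $E_{\infty}$ the shift relation of $F_2$ on $2^{F_2}$.
The following facts will be used.
\begin{itemize}
\item Every non-smooth orbit equivalence relation of a Borel $\mathbb{Z}$-action is bireducible with $E_0$, and every countable Borel equivalence relation reduces to $E_{\infty}$ \cite{djk}.
\item For a Polish group $G$, every Borel $G$-space has an equivariant Borel embedding into $F(G)^{\omega}$, where $F(G)$ is the space of closed subsets of $G$ (\cite{bk}, Theorem 2.6.1).
\item The relation $=^+$ does not reduce to an orbit equivalence relation of a Polish group with a complete left-invariant metric \cite{hjorth}.
\end{itemize}

\paragraph{Grey equivalence relations.}
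Let $Q$ be a linear order.
A {\em grey equivalence} on a set $Z$ is a symmetric function $v:Z^2\rightarrow Q$ such that
$$
v(x,z)\ge \min (v(x,y),v(y,z)) .
$$
This is the ultrametric form of the inequality defining a grey subgroup, with the order reversed.
We write $x\sim_q y$ for the cone $v(x,y)\ge q$.
A symmetric function is a grey equivalence exactly when all its cones are transitive.
Cones need not be reflexive.
Note that $v(x,y)\le v(x,x)$, and that
\begin{equation} \label{iso}
v(x,y)<v(y,z) \mbox{ implies } v(x,z)=v(x,y) .
\end{equation}

\paragraph{Amalgamation classes.}
We use many-sorted languages with partial functions.
Formally, every sort has a dummy element which serves as the value ``undefined''; we do not mention it again.

Let $\mathcal{C}$ be a class of finite structures in a finite language, closed under isomorphisms and substructures, with the joint embedding and amalgamation properties.
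Assume that the size of a $k$-generated member is bounded in terms of $k$.
Then the theory of the Fra\"{\i}ss\'{e} limit of $\mathcal{C}$ eliminates quantifiers (\cite{hodges}, Theorem 7.4.1).
Its models are exactly the structures $M$ whose finitely generated substructures belong to $\mathcal{C}$ and which have the {\em extension property}:
if $A\subseteq D$ are in $\mathcal{C}$, then every embedding of $A$ into $M$ extends to $D$.

\section{Theories of grey structures}

We begin this section with the statement of the main theorem.
Then we write down the axioms and prove that they have a complete generic extension.

\subsection{Hereditary classes}

Fix a countable set $\Lambda$ of labels and write it as an increasing union of finite sets $\Lambda_N$, $N\in\omega$.
A {\em labelled set} is a set in which every ordered pair of distinct elements has a label from $\Lambda$.
A {\em hereditary class} is a class $\mathcal{K}$ of finite labelled sets which is closed under isomorphisms and subsets and contains the one-point set.
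Let ${\bf X}_{\mathcal{K}}$ be the standard Borel space of labelled sets $R$ whose universe is a subset of $\omega$ and whose finite subsets belong to $\mathcal{K}$.
Let $\cong_{\mathcal{K}}$ be isomorphism on ${\bf X}_{\mathcal{K}}$.

\begin{thm} \label{main}
For every hereditary class $\mathcal{K}$ there is a complete first-order theory $T$ in a countable one-sorted language such that
$$
\cong_{\mathcal{K}}\ \le_B\ \cong_T\ \le_B\ \id\,\times\cong_{\mathcal{K}} .
$$
\end{thm}

The proof occupies the rest of this section and Section 3.
We fix $\mathcal{K}$ and work with infinitely many sorts until the last step.

\subsection{The axioms}

The language $L$ has sorts $Q$, $P_N$ and $Z_N$ for $N\in\omega$, and the following symbols:
\begin{itemize}
\item a relation $<$ on $Q$ and constants $c_k\in Q$, $k\in\omega$;
\item constants $e_k\in Z_N$, $k\in\omega$, and a function $v:Z_N^2\rightarrow Q$;
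\item a function $\lev :P_N\rightarrow Q$, binary relations $S_a$ on $P_N$ for $a\in\Lambda_N$, and a partial function $\tau$ from $P_N^2$ to $Q$;
\item a partial function $f$ from $Z_N\times P_N$ to $P_{N+1}$.
\end{itemize}
Each $N$ has its own copies of $e_k$, $v$, $\lev$, $S_a$, $\tau$ and $f$; we suppress this index.
The set $P_N(d)=\{ u\in P_N:\lev (u)=d\}$ is called the {\em fibre} of {\em level} $d$.

\begin{definicja} \label{grey}
A {\bf grey structure} is an $L$-structure satisfying the following universal axioms for all $N$.

{\rm (A1)} $Q$ is linearly ordered and $c_0<c_1<\dots$.

{\rm (A2)} $v$ is a grey equivalence on $Z_N$, and $v(e_k,e_m)=c_{\min (k,m)}$.

{\rm (A3)} Every $u\in P_N$ has $\lev (u)>c_N$.
Distinct points $u,u'$ of a fibre $P_N(d)$ form either a {\bf settled} or a {\bf waiting} pair.
In a settled pair each of $(u,u')$, $(u',u)$ satisfies exactly one $S_a$, which gives its label $a$, and $\tau$ is undefined.
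In a waiting pair no $S_a$ holds, and $c_N<\tau (u,u')=\tau (u',u)<d$.
On all other pairs the relations $S_a$ fail and $\tau$ is undefined.

{\rm (A4)} If all pairs in a finite subset of a fibre are settled, then this labelled set belongs to $\mathcal{K}$.

{\rm (A5)} Let $\lev (u)=d$.
If $f(z,u)$ is defined, then it has level $d$ and $z\sim_d z$.
If $z\sim_d z'$, then $f(z,u)$ and $f(z',u)$ are equal or both undefined.

{\rm (A6)} Let $u,u'$ be distinct points of a fibre such that $w=f(z,u)$ and $w'=f(z,u')$ are defined.
If $u,u'$ is settled, then $w,w'$ is a settled pair with the same labels.
If both pairs are waiting, then $\tau (w,w')\le\tau (u,u')$.
\end{definicja}

Thus $z\in Z_N$ names a partial map $P_N(d)\rightarrow P_{N+1}(d)$ which depends only on the $\sim_d$-class of $z$.
This map may merge a waiting pair or settle it, but it cannot postpone its deadline.

Let $L_n$ be the finite sublanguage with sorts $Q$, $P_N$ for $N\le n$ and $Z_N$ for $N<n$.
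It contains the constants $c_k$, $e_k$ of these sorts with $k\le n$, and all other symbols which involve only these sorts.
Let $\mathcal{C}_n$ be the class of finite $L_n$-structures satisfying those instances of the axioms which are written in $L_n$.

\subsection{Amalgamation}

The class $\mathcal{C}_n$ is closed under substructures.
The size of a $k$-generated member is bounded in terms of $k$ and $n$.
Indeed, no function takes values in $Z_N$, the function $f$ raises the index $N$, and no function has an argument in $Q$.
The constants generate the same substructure in all members of $\mathcal{C}_n$.
Hence joint embedding follows from the next lemma.

\begin{lem} \label{ap}
The class $\mathcal{C}_n$ has the amalgamation property.
\end{lem}

{\em Proof.}
Let $B_1,B_2\in\mathcal{C}_n$ intersect in a common substructure $A$.
Call a pair {\em mixed} if one of its members is in $B_1\setminus A$ and the other is in $B_2\setminus A$.
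Extend the two orders to a linear order on $Q(B_1)\cup Q(B_2)$.
For each $d\in Q(A)$ insert a new element $\theta_d$ immediately below $d$.
The universe of the amalgam consists of $B_1\cup B_2$ and these new elements.

A mixed pair in a fibre $P_N(d)$ has $d\in Q(A)$.
We declare it waiting, with deadline $\theta_d$.
Since $c_N<d$, we have $c_N<\theta_d<d$, so (A3) holds.
A set in which all pairs are settled lies in $B_1$ or in $B_2$, so (A4) holds.

For a mixed pair $z,z'\in Z_N$ put
$$
v(z,z')=\max \{ \min (v(z,a),v(a,z')) : a\in Z_N(A)\} .
$$
The set $Z_N(A)$ is not empty, since it contains $e_0$.
Thus for a mixed pair, $z\sim_q z'$ means that $z\sim_q a\sim_q z'$ for some $a\in A$.
The cones in $B_1$ and $B_2$ are symmetric, transitive and agree on $A$.
It follows that the extended cones are transitive, which gives (A2).

Now we define $f(z,u)$, where $\lev (u)=d$.
If $u\in A$, we use the value from a structure $B_i$ containing $z$.
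If $u\in B_i\setminus A$ and $z\sim_d z_i$ for some $z_i\in B_i$, we use the value of $f(z_i,u)$ in $B_i$.
By (A5) in $B_i$ it does not depend on the choice of $z_i$.
In the remaining case $f(z,u)$ is undefined.
This extends both given functions.
Axiom (A5) is clear for $u\notin A$.
For $u\in A$ only a mixed pair $z\sim_d z'$ needs attention.
Then $z\sim_d a\sim_d z'$ for some $a\in A$, and both values agree with $f(a,u)$.

It remains to verify (A6) for $z$ and $u,u'\in P_N(d)$.
If $u,u'\in A$, it holds in a structure $B_i$ containing $z$.
Suppose $u\in B_i\setminus A$ and $u'\in B_i$.
Since $f(z,u)$ is defined, $z\sim_d z_i$ for some $z_i\in B_i$.
By (A5) we may replace $z$ by $z_i$ and use (A6) in $B_i$.
Finally, a mixed pair is waiting with deadline $\theta_d$, and no deadline in a fibre of level $d$ exceeds $\theta_d$.
$\Box$

\bigskip

For an $L_{n+1}$-structure $A$ we write $A|L_n$ for its reduct to the sorts and symbols of $L_n$.

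\begin{lem} \label{expand}
Let $A\in\mathcal{C}_{n+1}$ and $A|L_n\subseteq D\in\mathcal{C}_n$.
Then there is $D^+\in\mathcal{C}_{n+1}$ such that $A\subseteq D^+$, $D^+|L_n=D$, and $f(z,u)$ is undefined for all $u\in P_n(D)\setminus A$.
\end{lem}

{\em Proof.}
Take the sorts $Z_n$, $P_{n+1}$ and the new constants from $A$.
On $Z_n\times P_n$ let $f$ be the partial function given in $A$.
Every new instance of an axiom either concerns only elements of $A$ or holds because $f$ is undefined.
$\Box$

\bigskip

Let $T_n$ be the theory of the Fra\"{\i}ss\'{e} limit of $\mathcal{C}_n$, and let $T^*=\bigcup_n T_n$.

\begin{prop} \label{theory}
The theory $T^*$ is consistent, complete and eliminates quantifiers.
Every grey structure embeds into a model of $T^*$.
\end{prop}

{\em Proof.}
We show that $T_n\subseteq T_{n+1}$.
Let $M\models T_{n+1}$, let $A_0$ be a finite $L_n$-substructure of $M$, and let $A_0\subseteq D_0\in\mathcal{C}_n$.
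Let $A$ be the $L_{n+1}$-substructure generated by $A_0$.
Amalgamate $D_0$ and $A|L_n$ over $A_0$, and expand the result by Lemma \ref{expand}.
The expansion embeds into $M$ over $A$, so $D_0$ embeds over $A_0$.
Hence $M|L_n\models T_n$.

This proves the first statement, since each formula belongs to some $L_n$.
A finite part of the diagram of a grey structure is realised in a member of some $\mathcal{C}_n$, and therefore in every model of $T^*$.
The second statement follows by compactness.
$\Box$

\section{Countable models}

In this section we attach three invariants to a countable model of $T^*$.
We prove that they determine the model, and that the third one can be any member of ${\bf X}_{\mathcal{K}}$.

\subsection{Invariants}

In a grey structure, we call $q\in Q$ {\em standard} if $q\le c_k$ for some $k$.
We call $z\in Z_N$ a {\em limit} if $v(z,e_k)=c_k$ for all $k$.
The constants $e_k$ are not limits.
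The following observations come from (\ref{iso}), (A2) and (A5).

\begin{quote}
(F1) If $z$ is not a limit, then $v(z,e_k)<c_k$ for some $k$.
For such $k$ we have $v(z,z')=v(z,e_k)$ whenever $z'$ is a limit or $z'=e_m$ with $m\ge k$.

(F2) If $z$ is a limit, then $z'$ is a limit if and only if $v(z,z')$ is nonstandard.

(F3) If $\lev (u)\le c_k$, then all limits and all $e_m$ with $m\ge k$ act on $u$ in the same way.
If $\lev (u)$ is nonstandard, then every $f(e_m,u)$ is undefined.
\end{quote}

Let $M\models T^*$, $z\in Z_N(M)$ and $\delta\le v(z,z)$.
Then $M$ contains an element $z^*$ with $v(z^*,z^*)=v(z^*,z)=\delta$; we call it a {\em $\delta$-restriction} of $z$.
To find it, add to the $L_{N+1}$-substructure generated by $z$ and $\delta$ a point $z^*$ with $v(z^*,z^*)=\delta$ and $v(z^*,x)=\min (\delta ,v(z,x))$, and apply the extension property.
By (F2), a restriction of a limit to a nonstandard $\delta$ is a limit.

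\begin{definicja}
Let $M$ be a countable model of $T^*$.
Its {\bf kind} is $0$ if $Q(M)$ has no nonstandard elements, $1$ if it has such elements but no least one, and $2$ if it has a least one.
Its {\bf support} is the set of all $N$ such that $Z_N(M)$ contains a limit.
\end{definicja}

Suppose that $M$ is of kind $2$, and let $d$ be its least nonstandard element.
By (F2), any two limits in $Z_N$ are $\sim_d$-equivalent.
So for $N$ in the support they all name the same partial map
$$
\varphi_N :P_N(d)\rightarrow P_{N+1}(d) .
$$
For other $N$ let $\varphi_N$ be the empty map.
A {\em thread} is an infinite sequence $(u_N)_{N\ge N_0}$ with $u_{N+1}=\varphi_N(u_N)$.
A {\em germ} is a class of threads under eventual equality.

\begin{lem} \label{settle}
If two threads have different germs, then their terms eventually form a settled pair with constant labels.
\end{lem}

{\em Proof.}
The threads never meet.
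By (A6), once the pair is settled it stays settled with the same labels.
Suppose that it is always waiting.
Its first deadline is below $d$, hence at most some $c_m$.
By (A6) all later deadlines are at most $c_m$.
For $N\ge m$ this contradicts (A3).
$\Box$

\bigskip

Thus the germs form a labelled set $R(M)$, which we call the {\bf core} of $M$.
By (A4) its finite subsets belong to $\mathcal{K}$.
For models of kinds $0$ and $1$ we put $R(M)=\emptyset$.
Isomorphic models clearly have the same kind, the same support and isomorphic cores.

\subsection{Uniqueness}

An element of a grey structure is {\em nonconstant} if it is not the value of a constant symbol.

\begin{lem} \label{fg}
A finitely generated grey structure has only finitely many nonconstant elements.
\end{lem}

{\em Proof.}
The nonconstant elements of the sorts $Z_N$ are among the generators.
By (F3), each point of $P_N$ has finitely many images under $f$, so every $P_N$ is finite.
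The points of all these sorts have only finitely many levels.
A standard level occurs in finitely many $P_N$ by (A3).
So does a nonstandard level, since only nonconstant names act at such a level.
Hence $\bigcup_N P_N$ is finite.
Finally, by (F1) the function $v$ takes finitely many nonconstant values.
$\Box$

\bigskip

The next lemma describes the extensions which are realised in every model.

\begin{lem} \label{realise}
Let $C$ be a finitely generated grey structure, $B$ a substructure of $C$, and $p$ an embedding of $B$ into a model $M$ of $T^*$.
Assume that

{\rm (a)} every nonstandard element of $Q(C)$ is greater than or equal to a nonstandard element of $Q(B)$;

{\rm (b)} if $Z_N(C)$ contains a limit, then so does $Z_N(B)$.

Then $p$ extends to an embedding of $C$ into $M$.
\end{lem}

{\em Proof.}
By Lemma \ref{fg} and (F1) we can choose $n$ with the following properties.
All nonconstant elements of $C$ lie in sorts of $L_n$.
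The element $c_n$ exceeds every standard element of $Q(C)$ which is nonconstant, or is a value of $\lev$, $\tau$ or $v$ on nonconstant arguments.
Moreover $v(z,e_n)<c_n$ for every nonconstant $z$ which is not a limit.

The nonconstant elements and the constants of $L_n$ form an $L_n$-substructure $C_n$ of $C$.
By the extension property, the restriction of $p$ to $B\cap C_n$ extends to an $L_n$-embedding $j:C_n\rightarrow M$.
Extend $j$ to the remaining constants in the only possible way.
We must check that the relations between nonconstant elements and these constants are preserved.

A standard nonconstant $q$ is below $c_n$, and so is $j(q)$.
If $q$ is nonstandard, then so is $j(q)$, by (a).
Hence $j$ preserves the order on $Q$.

Let $z\in Z_N$ be nonconstant and $m>n$.
If $z$ is not a limit, then $v(j(z),e_n)<c_n$.
By (F1), $v(z,e_m)=v(z,e_n)$ and $v(j(z),e_m)=v(j(z),e_n)$.
If $z$ is a limit, then by (b) and (F2) there is a limit $z'\in B$ with $v(z,z')$ nonstandard.
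Then $j(z')=p(z')$ is a limit and $v(j(z),j(z'))$ is nonstandard, so $j(z)$ is a limit.
In both cases $j(z)\not=e_m$ and the value $v(z,e_m)$ is preserved.

Finally let $u\in P_N(C)$.
If its level is nonstandard, then no constant acts on $u$ or on $j(u)$.
Otherwise $c_N<\lev (u)<c_n$, so $N<n$.
By (F3), every $e_m$ with $m>n$ acts on $u$ and on $j(u)$ as $e_n$ does.
Thus $j$ is an $L$-embedding.
$\Box$

\begin{prop} \label{unique}
Two countable models of $T^*$ with the same kind, the same support and isomorphic cores are isomorphic.
\end{prop}

{\em Proof.}
Let $M$ and $M'$ be such models.
For each kind we describe a nonempty family of isomorphisms $p:B\rightarrow B'$ between substructures of $M$ and $M'$.
We show that any $a\in M$ can be added to the domain of such $p$ within the family.
The argument for the range is symmetric, so back-and-forth gives $M\cong M'$.
Throughout, $C$ is the substructure generated by $B$ and $a$.

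\bigskip

{\bf Kind 0.}
Take all isomorphisms between finitely generated substructures.
There are no nonstandard elements and no limits, so Lemma \ref{realise} extends $p$ to $C$.

\bigskip

{\bf Kind 1.}
Take the same family.
Let $F$ be the finite set of all $N$ such that $Z_N(C)$ contains a limit and $Z_N(B)$ does not.
Choose a nonstandard $\delta\in Q(M)$ below all nonstandard elements of $C$.
For $N\in F$ let $z_N$ be a $\delta$-restriction of a limit from $Z_N(C)$.
Then $v(z_N,z)=\delta$ for every limit $z\in Z_N(C)$.
For other $z\in Z_N(C)$ the value $v(z_N,z)$ is given by (F1).
On points of $C$ of standard level, $z_N$ acts as a constant does, by (F3).
On points of $C$ of nonstandard level it does not act, by (A5).
Hence
$$
B_1=B\cup\{\delta\}\cup\{ z_N:N\in F\} \quad\mbox{and}\quad C_1=C\cup B_1
$$
are substructures of $M$.

The supports are equal, so $Z_N(M')$ contains a limit $y_N$ for each $N\in F$.
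Choose a nonstandard $\delta'$ below all nonstandard elements of $B'$ and below all $v(y_N,y_N)$.
Let $z'_N$ be a $\delta'$-restriction of $y_N$.
For $N\in F$ neither $Z_N(B)$ nor $Z_N(B')$ contains a limit.
So the description above shows that $\delta\mapsto\delta'$, $z_N\mapsto z'_N$ extends $p$ to an embedding of $B_1$.
Lemma \ref{realise} applies to $B_1\subseteq C_1$.

\bigskip

{\bf Kind 2.}
Let $d$ and $d'$ be the least nonstandard elements of $M$ and $M'$.
For each $N$ in the support fix limits $z_N\in Z_N(M)$ and $z'_N\in Z_N(M')$ with $v(z_N,z_N)=d$ and $v(z'_N,z'_N)=d'$.
They exist as restrictions.
A substructure of $M$ is {\em anchored} if it is generated by $d$, all $z_N$ and a finite set.
We use the same term in $M'$.

\bigskip

{\bf Claim.}
If $C$ is anchored, then each of its sorts has finitely many nonconstant elements, and for all large $N$ the following hold.
The sort $Z_N(C)$ has no nonconstant elements other than $z_N$.
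The set $P_N(C)$ lies in $P_N(d)$, all its pairs are settled, and $\varphi_N$ maps it bijectively onto $P_{N+1}(C)$.

\bigskip

{\em Proof.}
The statement about $Z_N$ is clear.
As in Lemma \ref{fg}, every $P_N(C)$ is finite and only finitely many levels occur in these sorts.
Standard levels disappear for large $N$ by (A3).
Levels above $d$ disappear too, since neither $z_N$ nor the constants act at them.
Hence $P_{N+1}(C)=\varphi_N(P_N(C))$ for large $N$.
The sizes of these sets do not increase, so $\varphi_N$ is eventually total and injective on $P_N(C)$.
From then on $P_N(C)$ consists of the terms of finitely many threads with distinct germs, and Lemma \ref{settle} applies.
In particular $C$ has finitely many waiting pairs, so $Q(C)$ has finitely many nonconstant elements.
The claim is proved.

\bigskip

Fix an isomorphism $\sigma :R(M)\rightarrow R(M')$.
Our family consists of isomorphisms $p:B\rightarrow B'$ between anchored substructures such that $p(d)=d'$, $p(z_N)=z'_N$, and $p$ takes each thread of $B$ with germ $r$ to a thread with germ $\sigma (r)$.
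It contains the obvious isomorphism between the smallest anchored substructures, in which all $P_N$ are empty.

Given $p$ and $a$, let $R_B\subseteq R_C$ be the finite sets of germs of threads of $B$ and of $C$.
For large $N$ the claim identifies $P_N(B)\subseteq P_N(C)$ with $R_B\subseteq R_C$, as labelled sets.
For each $r\in R_C$ choose a thread of $M'$ with germ $\sigma (r)$; for $r\in R_B$ use the one provided by $p$.
Take $K$ so large that for all $N\ge K$ the claim holds for $B$ and $C$, and the $N$-th terms of the chosen threads are defined, distinct and pairwise settled.
Since $\sigma$ preserves labels, these threads extend $p$ to an embedding $p^+$ of the substructure
$$
B^+=B\cup\bigcup_{N\ge K}P_N(C) .
$$

Remove from $B^+$ and from $C$ the elements $z_N$ with $N\ge K$ and all points of $P_N$ with $N>K$.
By (F3) and the claim, we obtain substructures $B^-\subseteq C^-$ with finitely many nonconstant elements.
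They satisfy (a) and (b) of Lemma \ref{realise}, because $B^-$ contains $d$ and every $z_N$ with $N<K$.
So the restriction of $p^+$ to $B^-$ extends to an embedding $j$ of $C^-$.

Every instance of a basic relation or function of $C$ which involves a removed element involves only elements of $B^+$.
Hence $j\cup p^+$ is an embedding of $C$, and its image is anchored.
Every thread of $C$ eventually lies in $B^+$, so this embedding acts on germs as $\sigma$ does.
Thus it belongs to the family.
$\Box$

\subsection{Existence and reduction}

\begin{prop} \label{exist}
There is a Borel map which assigns to each $R\in {\bf X}_{\mathcal{K}}$ a countable model $M_R$ of $T^*$ of kind $2$, with support $\omega$ and with $R(M_R)\cong R$.
\end{prop}

{\em Proof.}
Let $R_N=R\cap [0,m)$, where $m\le N$ is the largest number such that all labels in this set belong to $\Lambda_N$.
The finite sets $R_N$ increase to $R$.

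Define a grey structure $B$ as follows.
The sort $Q(B)$ consists of the constants and one element $d$ above them.
The sort $Z_N(B)$ consists of the constants and one limit $z_N$ with $v(z_N,z_N)=d$.
The sort $P_N(B)$ is a copy of $R_N$ of level $d$ in which all pairs are settled, with the labels of $R$.
The map $f(z_N,\cdot )$ is the inclusion $R_N\subseteq R_{N+1}$, and the constants do not act.
By Proposition \ref{theory}, $T^*$ together with the diagram of $B$ is a consistent complete theory $T_R$.

For $x\in P_N$ put $x^{(N)}=x$ and $x^{(n+1)}=f(z_n,x^{(n)})$ for $n\ge N$.
Consider the following partial types.
\begin{quote}
$\Sigma (x)$: $c_k<x<d$ for all $k$.

$\Sigma_N(x)$: $x\in P_N(d)$, and for all $n\ge N$ the element $x^{(n)}$ is defined and is not in the finite set $P_n(B)$.
\end{quote}
In a model of $T_R$ which omits them, $d$ is the least nonstandard element and every thread eventually lies in $B$.
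Such a model has the required invariants.
By the omitting types theorem it suffices to show that no consistent formula $\psi (x)$ over $B$ implies one of these types.
We may assume that $\psi$ is quantifier-free.

Suppose that $\psi$ implies $\Sigma$.
No function has an argument in $Q$, so $\psi$ only compares $x$ with finitely many elements of $Q(B)$.
Since it holds for a realisation of $\Sigma$, it holds for $c_m$ when $m$ is large.
This is a contradiction.

Suppose that $\psi$ implies $\Sigma_N$, and let $a$ satisfy $\psi$ in a model $M$ of $T_R$.
For $n\ge N$ let $A$ be the $L_{n+1}$-substructure of $B$ generated by $d$, the elements $z_i$ with $i\le n$, and the sets $P_i(B)$ with $i\le n+1$.
Take $n$ so large that $\psi$ is an $L_n$-formula with parameters from $A|L_n$.
Let $D$ be the $L_n$-substructure of $M$ generated by $a$ and $A|L_n$.
Then $a^{(n)}\in P_n(D)\setminus A$.
Let $D^+$ be given by Lemma \ref{expand}, and embed it into $M$ over $A$.
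The image $b$ of $a$ satisfies $\psi$, but $b^{(n+1)}$ is undefined.
This is again a contradiction.

Carry out the Henkin construction of the omitting types theorem with fixed enumerations, always making the first available choice.
Each step asks only whether certain sentences are consistent with $T_R$.
By quantifier elimination these are Borel questions about $R$.
Hence the resulting model $M_R$ is a Borel function of $R$.
$\Box$

\bigskip

{\em Proof of Theorem \ref{main}.}
By Propositions \ref{unique} and \ref{exist}, the map $R\mapsto M_R$ reduces $\cong_{\mathcal{K}}$ to $\cong_{T^*}$.
The kind and the support of $M$ are Borel functions of $M$.
So is the core, if we represent each germ by the first point, in a fixed enumeration of $\bigcup_N P_N$, which begins a thread with that germ.
By Proposition \ref{unique} these three invariants reduce $\cong_{T^*}$ to $\id\,\times\cong_{\mathcal{K}}$.

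Let $T$ be the one-sorted version of $T^*$.
In it the sorts become disjoint unary predicates, functions are replaced by their graphs, and all relations fail outside the appropriate sorts.
The theory $T$ is complete.
Indeed, its reduct to the symbols and sorts of $L_n$ describes a model of $T_n$ together with an infinite set without structure.
A countable model of $T$ is a countable model of $T^*$ together with a set of unsorted elements, and only the size of this set matters.
Therefore
$$
\cong_{T^*}\ \le_B\ \cong_T\ \le_B\ \id\,\times\cong_{T^*} .
$$
Since $\id\times\id\sim_B\id$, the theorem follows.
$\Box$

\begin{remark}
{\em
The proof of Lemma \ref{realise} shows that a finitely generated grey structure is determined by some finite $C_n$ together with the lists of its nonstandard elements and limits.
Hence $T$ has countably many types, as Marker's theorem requires.
A finite tuple contains names for only finitely many of the maps $\varphi_N$, so its type does not see the core.
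}
\end{remark}

\section{Universal actions}

In this section $G$ is a Polish group with a basis of neighbourhoods of the identity consisting of open normal subgroups $V_0\supseteq V_1\supseteq\dots$.
Equivalently, the $V_n$ are the cones of a conjugation-invariant ultrametric grey subgroup which generates the topology.
Countable groups and their countable products are of this form.
The group $G$ is the inverse limit of the countable groups $G/V_n$, so every chain of cosets of the $V_n$ has nonempty intersection.

Let $J$ be the disjoint union of the sets $G/V_n$, and let $I=\omega\times J$.
The group $G$ acts on $I$ through the second coordinate.
Let $E_G$ be the orbit equivalence relation of the induced action on subsets of $I$.
The map
$$
(F_m)_{m\in\omega}\mapsto \{ (m,gV_n): gV_n\cap F_m\not=\emptyset\}
$$
is an equivariant Borel embedding of $F(G)^{\omega}$ into $2^I$.
Hence every orbit equivalence relation of a Borel $G$-action reduces to $E_G$.
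In particular $\id\times E_G\le_B E_G$.

\begin{thm} \label{groups}
There is a complete first-order theory $T$ in a countable language such that $\cong_T\ \sim_B E_G$.
\end{thm}

Label each ordered pair of distinct elements of $I$ by its $G$-orbit in $I^2$.
There are countably many labels.
Let $\mathcal{K}$ be the class of finite labelled sets which embed into $I$.

\begin{lem} \label{homog}
Let $S\subseteq I$ have at least two elements.
Then every label-preserving injection $\sigma :S\rightarrow I$ is the restriction of an element of $G$.
\end{lem}

{\em Proof.}
For $i\in S$ let $C_i=\{ g\in G: gi=\sigma (i)\}$.
Since $\sigma$ preserves labels, $C_i\cap C_j\not=\emptyset$ for distinct $i,j\in S$.
The stabiliser of $i$ is one of the subgroups $V_n$, because they are normal.
Thus the sets $C_i$ are pairwise intersecting cosets of the $V_n$.
They form a chain, so they have a common element.
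$\Box$

\bigskip

{\em Proof of Theorem \ref{groups}.}
Identify $I$ with $\omega$, so that its subsets become members of ${\bf X}_{\mathcal{K}}$.
The map
$$
S\mapsto (\{ 0\}\times J)\cup\{ (m+1,x):(m,x)\in S\}
$$
is equivariant and injective, and its values are infinite.
By Lemma \ref{homog} it reduces $E_G$ to $\cong_{\mathcal{K}}$.

Conversely, let $R\in {\bf X}_{\mathcal{K}}$ have at least two elements.
Every finite initial segment of $R$ embeds into $I$.
By Lemma \ref{homog}, any embedding of an initial segment with at least two elements extends to the next one.
Always choosing the first extension, we obtain a copy of $R$ in $I$ as a Borel function of $R$.
By the same lemma, two such copies are isomorphic exactly when they are $E_G$-equivalent.
The sets $R$ with fewer than two elements form only two classes.
Hence $\cong_{\mathcal{K}}\ \le_B\id\times E_G$.
For the theory $T$ of Theorem \ref{main} we get
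$$
E_G\ \le_B\ \cong_{\mathcal{K}}\ \le_B\ \cong_T\ \le_B\ \id\times\id\times E_G\ \le_B\ E_G .
$$
$\Box$

\begin{cor} \label{answer}
Each of $E_0$, $E_{\infty}$ and $E_0^{\omega}$ is Borel bireducible with the isomorphism relation of a complete first-order theory in a countable language.
These relations lie strictly between $\id$ and $=^+$, and the first two are essentially countable.
\end{cor}

{\em Proof.}
The relation $E_{\mathbb{Z}}$ is not smooth, so it is bireducible with $E_0$.
The relation $E_{F_2}$ is countable and lies above $E_{\infty}$, so it is bireducible with $E_{\infty}$.
Apply Theorem \ref{groups}.

For $E_0^{\omega}$ take $\omega$ copies, on disjoint sorts, of the theory obtained for $G=\mathbb{Z}$.
This theory is complete, and its isomorphism relation is bireducible with $E_0^{\omega}$.
The passage to one sort adds at most a factor $\id$, as in the proof of Theorem \ref{main}, and $\id\times E_0^{\omega}\le_B E_0^{\omega}$.

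None of the three relations is smooth.
Each of them reduces to $=^+$: send a point to its class, tagging the coordinates in the case of $E_0^{\omega}$.
Each is induced by a group with a complete left-invariant metric, so $=^+$ does not reduce to it.
$\Box$

\begin{remark}
{\em
By a theorem of S.~Solecki \cite{solecki}, the relation $E_G$ is not Borel for $G=\mathbb{Z}^{\omega}$.
Thus Theorem \ref{groups} also gives a complete theory whose isomorphism relation is not Borel, although it is bireducible with an orbit equivalence relation of an abelian Polish group.

Hjorth and Kechris also asked the broader question of exactly which Borel equivalence relations arise from first-order theories.
We do not settle it.
In particular we do not know if every countable Borel equivalence relation is bireducible with some $\cong_T$.
Our theories contain a dense order, and we do not know if $E_0$ can be realised by a stable theory.
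}
\end{remark}

\end{document}
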